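\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\gd}{\mathfrak{d}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\gn}{\mathfrak{n}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\gq}{\mathfrak{q}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bl}{\mathbf{l}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\Ap}{\A_{F,\mathbf{f}}^{(p)}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\Qpbar}{\overline{\Q}_p}
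\newcommand{\Fpbar}{\overline{\F}_p}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\mult}{mult}
\def\smallmat#1#2#3#4{\bigl(\begin{smallmatrix}{#1}&{#2}\\{#3}&{#4}\end{smallmatrix}\bigr)}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{ithm}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[A local formula for mod $p$ Hilbert modular forms]{A local formula for Hilbert modular forms of arbitrary weight in characteristic $p$}
\author{Claude}
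\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a totally real field and let $p\ge 7$ be a prime, arbitrarily ramified in $F$. Under the Taylor--Wiles hypothesis, we determine the Hecke module of mod $p$ Hilbert cusp forms of any weight, including partial weight one. Its dual is the tensor product of the global Galois deformation ring with modules constructed from crystalline deformation rings at the primes over $p$. We deduce that the set of weights in which a Galois representation is geometrically modular depends only on its restrictions to the decomposition groups over $p$, as conjectured by Diamond and Sasaki, and we give a local criterion for each weight and a product formula for its multiplicity.
\end{abstract}

\maketitle

\section{Introduction}
Serre's recipe for the weight of a modular mod $p$ representation of $G_\Q$ involves only its restriction to a decomposition group at $p$. In the form proved by Edixhoven~\cite{Edi}, the recipe accounts for all weights, including weight one, where modular forms need not lift to characteristic zero. It has two generalizations to a totally real field $F$. The first, due to Buzzard, Diamond and Jarvis~\cite{BDJ}, concerns the cohomology of local systems. Under the Taylor--Wiles hypothesis, Gee and Kisin~\cite{GK} showed that the resulting set of weights is local, and Gee, Liu and Savitt~\cite{GLS} then computed it.

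The second generalization concerns mod $p$ Hilbert modular forms, that is, sections of automorphic line bundles on the special fibre of a Hilbert modular variety. Diamond and Sasaki~\cite{DS1,DS2} conjecture that the set of weights in which a representation $\rhobar$ arises is again local, and that it is described by crystalline lifts. The weight-shifting operators of Diamond~\cite{D} were constructed with the ramified case of this conjecture in view. There are results for real quadratic fields and totally split primes~\cite{DS1,DS2,SY}, and in parallel weight one~\cite{DDW}. If $p\ge7$ is unramified and the weights are at most $p+1$, then Kansal, Levin and Savitt~\cite{KLS} reduce the existence of the predicted crystalline lifts to the case of regular weights; see also Wiersema~\cite{Wier}. The last two works compare an irregular weight with nearby regular ones, using partial Hasse invariants and partial $\Theta$-operators.

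Here we use the partial Frobenius operators of \cite{D} to move an arbitrary weight far into the ample cone. We describe the forms of the large weight integrally, and then recognize the original space inside them. The main contributions are:
\begin{itemize}
\item a vanishing theorem on Pappas--Rapoport models which is uniform in the level (Theorem~\ref{thm:vanishing});
\item an integral $R=\T$ theorem in large weights (Theorem~\ref{thm:deep});
\item a formula for the Hecke module of mod $p$ cusp forms of any weight (Theorem~\ref{thm:main});
\item a necessary and sufficient local condition for geometric modularity (Theorem~\ref{thm:weights}).
\end{itemize}
There is no restriction on the ramification of $p$, on the size, parity or regularity of the weight, or on the local representations.

\bigskip

To state the results, let $F\ne\Q$, let $S_p$ be the set of primes over $p$, and let $\Sigma=\coprod_{\gp\in S_p}\Sigma_\gp$ be the set of embeddings $F\to\Qpbar$. A weight is a pair $(\bk,\bl)\in\Z^\Sigma\times\Z^\Sigma$. The partial Hasse invariant $H_\theta$ has weight $(\bh_\theta,\mathbf{0})$, where $\bh_\theta=n_\theta\be_{\sigma^{-1}\theta}-\be_\theta$ and $n_\theta\in\{1,p\}$ (see \S\ref{sec:operators}). Define the {\em depth} of $\bk$ to be $\min_\theta(n_\theta k_\theta-k_{\sigma^{-1}\theta})$. The weights of non-negative depth form the minimal cone $\Xi=\prod_\gp\Xi_\gp$. By a theorem of Diamond and Kassaei~\cite{DK}, every mod $p$ form is a product of partial Hasse invariants and a form whose weight is in $\Xi$, so it suffices to consider $\bk\in\Xi$.

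We consider continuous representations $\rhobar:G_F\to\GL_2(\F)$, where $\F=\CO/\varpi$ is the residue field of a sufficiently large $p$-adic field, under the hypothesis
\begin{equation}\tag{H}
\text{$p\ge 7$, $\rhobar$ is modular, and $\rhobar|_{G_{F(\zeta_p)}}$ is absolutely irreducible.}
\end{equation}
Modularity is equivalent to geometric modularity of some weight (see \cite{DS1,DS2}). In \S\ref{sec:whittaker} we define a cofinal set of {\em admissible} levels $\gn$ prime to $p$, and spaces of cusp forms $S_{\bk,\bl}(\gn;\F)$. Let $\gm$ be the maximal ideal attached to $\rhobar$ in the Hecke algebra away from $p\gn$. Let $R$ be the ring of deformations of $\rhobar$ with fixed determinant which are unramified outside $p\gn$; no condition is imposed at $p$. It is an algebra over the completed tensor product $R_p$ of the local lifting rings $R_\gp$.

For a regular weight $(\bw,\bl)$ at $\gp$, let $R_\gp^{\bw,\bl}$ be the quotient of $R_\gp$ parametrizing lifts which, up to a fixed twist, are crystalline of that weight and lie on a {\em modular} component. This means a component met by some Hilbert eigenform over some totally real field (Definition~\ref{def:modular}), so the ring depends only on $\rhobar_\gp=\rhobar|_{G_{F_\gp}}$ and the weight. The normalized trace of crystalline Frobenius $a_\gp\in R_\gp^{\bw,\bl}[1/p]$ is integral over $R_\gp^{\bw,\bl}$. We put $B_\gp^{\bw,\bl}=R_\gp^{\bw,\bl}[a_\gp]$ and
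\begin{equation}\label{eqn:P}
P_\gp^{\bw,\bl,n}=B_\gp^{\bw,\bl}\Big/\Bigl(\varpi B_\gp^{\bw,\bl}+\sum_{0\le i<n}R_\gp^{\bw,\bl}a_\gp^i\Bigr).
\end{equation}
An {\em amplification} of $\bk\in\Xi_\gp$ is a pair $(n,\bw)$, where $n\ge0$ is divisible by $[F_\gp:\Q_p]$ and
\begin{equation}\label{eqn:amp}
\bw=p^{n/e_\gp}\bk+\sum_{\theta\in\Sigma_\gp}c_\theta\bh_\theta\qquad\text{for integers $0\le c_\theta<p^{n/e_\gp}$}.
\end{equation}
Here $e_\gp$ is the ramification index. Every $\bk\in\Xi_\gp$ has amplifications of arbitrarily large depth. We call a weight {\em deep} if its depth exceeds the constant of Theorem~\ref{thm:vanishing}, which depends only on $F$ and $p$. The main result is the following (Theorem~\ref{thm:main}):

\begin{ithm}\label{ithm:main}
Suppose that $\rhobar$ satisfies {\rm(H)}, $\gn$ is admissible, $\bk\in\Xi$ and $\bl\in\Z^\Sigma$. For each $\gp\in S_p$, let $(n_\gp,\bw_\gp)$ be an amplification of $\bk_\gp$ with $\bw_\gp$ deep. Then there is an isomorphism of Hecke modules
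$$\Hom_\F(S_{\bk,\bl}(\gn;\F)_\gm,\F)\;\cong\; R\otimes_{R_p}\widehat{\bigotimes_{\gp\in S_p}}P_\gp^{\bw_\gp,\bl_\gp,n_\gp}.$$
\end{ithm}

This is a modularity lifting theorem for deformations to Artinian $\F$-algebras, valid in every weight (Corollary~\ref{cor:artin}). To extract the weights of $\rhobar$ itself, let $\deg(\rhobar_\gp,\bw,\bl)$ be the least degree of a monic polynomial over $R_\gp^{\bw,\bl}$ having $a_\gp$ as a root, or $0$ if the ring is zero. We obtain (Theorem~\ref{thm:weights}):

\begin{ithm}\label{ithm:weights}
In the situation of Theorem~\ref{ithm:main}, the integer
$$m(\rhobar_\gp,\bk_\gp,\bl_\gp)=\max\{0,\ \deg(\rhobar_\gp,\bw_\gp,\bl_\gp)-n_\gp\}$$
is independent of the amplification, and
$$\dim_\F S_{\bk,\bl}(\gn;\F)[\gm]=\prod_{\gp\in S_p}m(\rhobar_\gp,\bk_\gp,\bl_\gp).$$
The representation $\rhobar$ is geometrically modular of weight $(\bk,\bl)$ if and only if all the factors are positive.
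\end{ithm}

In particular the locality predicted by Diamond and Sasaki holds (Corollary~\ref{cor:local}):

\begin{ithm}\label{ithm:local}
If $\rhobar$ satisfies {\rm(H)}, then the set of all weights in which it is geometrically modular is a product $\prod_{\gp\in S_p}W(\rhobar_\gp)$, where $W(\rhobar_\gp)$ depends only on $\rhobar_\gp$ and on the local field $F_\gp$ with its ordered embeddings.
\end{ithm}

We should be clear about what is not proved. Theorem~\ref{ithm:local} is the geometric counterpart of the theorem of Gee and Kisin, and we do not have a counterpart of the computation in \cite{GLS}. In particular we do not decide whether our criterion agrees with the one in terms of crystalline lifts proposed in \cite{DS1,DS2}. Nor do we prove that every component of a crystalline lifting ring is modular; this would follow from the Breuil--M\'ezard conjecture, and it is not needed.

The prototype of \eqref{eqn:P} is the description of weight one forms over $\Q$ by the failure of $T_p$ to lie in the prime-to-$p$ Hecke algebra of weight $p$, as in the doubling arguments of Wiese~\cite{Wie} and Calegari--Geraghty~\cite{CG}. For $F=\Q$, Bao~\cite{Bao} has combined the patching of coherent cohomology with the $q$-expansion principle to study crystalline deformation rings, and our proof in \S\ref{sec:deep} has the same outline. It requires two new inputs. In \S\ref{sec:positivity} we prove the vanishing theorem, after extending to ramified primes a positivity result of D.~Yang~\cite{DY}. In \S\ref{sec:deformation} we show that every $\rhobar$ satisfying (H) sees all the modular components. This rests on work of Calegari, Emerton and Gee~\cite{CEG}, and is closely related to a recent theorem of Dieulefait~\cite{Die} (see Remark~\ref{rmk:dieulefait}). The main results are deduced in \S\ref{sec:arbitrary}.

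\section{Preliminaries}
\subsection{Weights and operators}\label{sec:operators}
We follow the notation of \cite{D}. For $\gp\in S_p$, let $d_\gp=e_\gp f_\gp=[F_\gp:\Q_p]$ and write $\Sigma_\gp=\{\theta_{\gp,i,j}\}$, where $i\in\Z/f_\gp\Z$ and $1\le j\le e_\gp$. The permutation $\sigma$ shifts the indices to the right in the lexicographic order; $n_\theta=p$ if $j=1$, and $n_\theta=1$ otherwise. Let $s_\gp$ be the endomorphism of $\Z^\Sigma$ sending $\be_\theta$ to $n_\theta\be_{\sigma^{-1}\theta}$ for $\theta\in\Sigma_\gp$ and fixing the other $\be_\theta$. Thus $s_\gp^{d_\gp}=p^{f_\gp}$ on $\Z^{\Sigma_\gp}$. Since $\bh_\theta=(s_\gp-1)\be_\theta$, the weight $(p^{f_\gp}-1)\be_\theta$ is a non-negative combination of the $\bh_{\theta'}$. The same is therefore true of a multiple of any element of $\Xi$, which shows that amplifications of arbitrarily large depth exist.

Let $\chi_\bk=\prod\theta^{k_\theta}:\CO_{F,p}^\times\to\CO^\times$, and choose a totally positive generator $\varpi_\gp$ of $\gp\CO_{F,(p)}$. We enlarge $\CO$ whenever convenient; in particular all irreducible components will be geometrically irreducible. By Chevalley's theorem we may fix an integer $N_0\ge3$, prime to $p$, such that every unit congruent to $1$ modulo $N_0$ is totally positive and congruent to $1$ modulo $p$. All levels $U$ will be prime to $p$ and contained in $U(N_0)$.

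Let $Y_U$ be the Pappas--Rapoport model over $\CO$. It is the quotient by $\CO_{F,(p),+}^\times$ of a moduli space $\wt{Y}_U$ of abelian varieties. We write $\ol{Y}_U$ for its special fibre and $X_U$ for the minimal compactification of $\ol{Y}_U$. Mod $p$ forms of weight $(\bk,\bl)$ are sections of $\CL^\bk\otimes\CN^\bl$, where $\CL^\bk=\bigotimes\CL_\theta^{k_\theta}$ and $\CN^\bl=\bigotimes\CN_\theta^{l_\theta}$. By the choice of $N_0$, these extend to line bundles on $X_U$, and $\CN^\bl$ is trivial there \cite[\S\S3.2, 7.2]{D}.

We multiply the action of $g\in\GL_2(\Ap)$ in \cite{D} by $|\det g|$. The Galois representation attached to an eigenform is normalized so that a geometric Frobenius $\Frob_v$ has characteristic polynomial $X^2-T_vX+\Nm(v)S_v$. Uniformizers correspond to geometric Frobenius elements, and the cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$. As in \cite{DS1,DS2}, $\rhobar$ is {\em geometrically modular} of weight $(\bk,\bl)$ if it is attached to a mod $p$ eigenform of that weight and some level prime to $p$.

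We only use $q$-expansions at the cusps represented by diagonal matrices. These meet every component and are permuted by the partial Frobenius endomorphisms. Such an expansion is indexed by an invertible $\CO_F$-module $M$, and we say that the indices in $\gp^iM-\gp^{i+1}M$ have {\em $\gp$-order} $i$. We need the following results of \cite{D}.
\begin{itemize}
\item[(D1)] The $H_\theta$ commute with the Hecke action and have non-zero constant $q$-expansions. Their divisors $Z_\theta$ are smooth and meet transversally \cite[\S\S4, 8.1]{D}.
\item[(D2)] The partial Frobenius $\Phi_\gp$ is a finite bijective endomorphism of $\ol{Y}_U$ such that $\Phi_\gp^*\CL^\bk\cong\CL^{s_\gp\bk}$. It is defined by an isogeny $A\to A/H$ with $H\subset A[\gp]$. The $(\gp,i)$-component of the cokernel of this isogeny on de Rham cohomology is $\CL^{s_\gp\be_\theta}$, where $\theta=\theta_{\gp,i,1}$ \cite[\S6]{D}.
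\item[(D3)] Pull-back by $\Phi_\gp$ gives an injective Hecke-equivariant operator $V_\gp$, denoted $V_\gp^0$ in \cite{D}, from weight $(\bk,\bl)$ to weight $(s_\gp\bk,\bl)$. For $\theta\in\Sigma_\gp$ it sends $H_\theta$ to a non-zero scalar multiple of $H_{\sigma^{-1}\theta}^{n_\theta}$. It permutes the $q$-expansions, raising $\gp$-orders by one and preserving the other orders \cite[\S\S6.2, 8.3, 9.3]{D}.
\item[(D4)] A form of weight $(s_\gp\bk,\bl)$ whose coefficients of $\gp$-order zero vanish is killed by the partial $\Theta$-operators at $\gp$, and hence lies in the image of $V_\gp$ \cite[Thm.~9.1.1]{D}.
\end{itemize}

\subsection{Forms in characteristic zero}\label{sec:char0}
The bundle $\CL^\bk\otimes\CN^\bl$ descends to $Y_U$ in characteristic zero only if $\bk+2\bl$ is parallel. We remove this restriction by a twist which is trivial modulo $\varpi$. Let $\langle\cdot\rangle:\CO^\times\to1+\varpi\CO$ be the projection and put
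$$\lambda=\chi_{\bl-\mathbf{1}}\,\langle\chi_{\bk+2\bl-\mathbf{2}}\rangle^{-1/2},$$
so that $\chi_\bk\lambda^2$ has finite order prime to $p$. On $\wt{Y}_U$ the bundle $\CN^\bl$ has a trivialization on which $\CO_{F,(p),+}^\times$ acts by $\chi_\bl$ \cite[\S3.2]{D}. If we replace this character by $\chi_{\mathbf{1}}\lambda$, then $\CL^\bk\otimes\CN^\bl$ descends to $Y_U$, and its reduction is unchanged.

Let $\CS_{\bk,\bl}$ be the sheaf on $Y_U^{\min}$ of sections of this bundle with vanishing constant terms. For $A=\CO$, $\F$ or $\Qpbar$, let $S_{\bk,\bl}(U;A)=H^0(\CS_{\bk,\bl}\otimes A)$. The completion of $\CS_{\bk,\bl}$ at a cusp is described in \cite[Prop.~7.2.1]{D}. Since units act freely on the non-zero indices, it is a product of copies of $\CO$, one for each orbit of indices. In particular $S_{\bk,\bl}(U;\F)$ is the space of all mod $p$ cusp forms.

Fix $\Qpbar\cong\mathbb{C}$ compatibly with the embeddings of $\ol{\Q}$. The character $\nu\mapsto\lambda(\nu)\prod\theta(\nu)^{k_\theta/2}$ of $\CO_{F,(p),+}^\times$, defined using positive square roots, has finite order. By Chevalley's theorem it extends to a smooth character $\xi$ of $(\Ap)^\times$, also of finite order. If all $k_\theta\ge2$, then complex uniformization gives
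\begin{equation}\label{eqn:automorphic}
\varinjlim_U S_{\bk,\bl}(U;\Qpbar)\cong\bigoplus_\pi\pi^{(p)}\otimes(\xi\circ\det).
\end{equation}
Here $\pi$ runs over the cuspidal automorphic representations of $\GL_2(\A_F)$ of weight $\bk$ which have central character of finite order and are unramified over $p$, and $\pi^{(p)}$ is the factor away from $p\infty$.

\subsection{Whittaker functionals}\label{sec:whittaker}
Fix an absolutely irreducible, totally odd $\rhobar$. Let $\psi$ be the Teichm\"uller lift of $\ol\epsilon\det\rhobar$, viewed also as a character of the centre $Z$ of $\GL_2(\Ap)$. We call an ideal $\gn$ prime to $p$ {\em admissible} if it is divisible by $N_0$ and by the prime-to-$p$ conductor $\gn(\rhobar)$, and $v(\gn)\ge v(\gn(\rhobar))+2$ for all $v|\gn$. At such $v$, the conductor of any lift of $\rhobar$ then divides $\gn$. Let $S$ be the set of primes dividing $p\gn$.

Choose an additive character $\phi$ of $\Ap$ of conductor $\gn^2$, and view it as the character $\smallmat abcd\mapsto\phi(b)$ of $U(\gn)$. If $Q$ is a finite set of primes disjoint from $S$, let $\Delta_Q$ be the maximal $p$-quotient of $\prod_{v\in Q}(\CO_F/v)^\times$. Let $U_1(Q)$ be the kernel of the map $U_0(Q)\to\Delta_Q$ defined by $a/d$. We define
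$$S_{\bk,\bl}(\gn,Q;A)\subset S_{\bk,\bl}(U(\gn^2)\cap U_1(Q);A)$$
as the subspace on which $Z$ acts by $\psi$ and $U(\gn)\cap U_1(Q)$ acts by $\phi$. It is a module over the $\CO$-algebra $\T_Q$ generated by the $T_v$ for $v\notin S\cup Q$, the $U_v$ for $v\in Q$, and $\Delta_Q$. We omit $Q$ when it is empty, and we let $\gm\subset\T$ be generated by $\varpi$ and the $T_v-\tr\rhobar(\Frob_v)$.

Let $c_m(f)$ denote the coefficients of the $q$-expansion of a cusp form $f$ at the standard cusp,\footnote{The coefficients may lie in an unramified extension of $A$. This is harmless, since the assertions we draw from them can be checked after such an extension.} where $m\in\gd^{-1}\CO_{F,(p)}$ is totally positive and $\gd$ is the different. If $\phi_0$ is the standard additive character, then
$$c_m(\smallmat1x01f)=\phi_0(mx)c_m(f),\qquad c_m(\diag(\nu,1)f)=\lambda(\nu)c_{\nu m}(f)$$
for $x\in\Ap$ and $\nu\in\CO_{F,(p),+}^\times$. Choose a totally positive generator $m_0$ of $\gd^{-1}\CO_{F,(p)}$. For $\bi\in\Z_{\ge0}^{S_p}$, put $m_\bi=m_0\prod\varpi_\gp^{i_\gp}$, define $t_\bi\in(\Ap)^\times$ by $\phi_0(m_\bi t_\bi x)=\phi(x)$, and let
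$$W_\bi(f)=c_{m_\bi}(\diag(t_\bi,1)f).$$
Thus $W_\bi$ is a $\phi$-Whittaker functional. Up to units, the $W_\bi(\diag(t,1)f)$ for $t\in(\Ap)^\times$ are the coefficients of $f$ which have $\gp$-order $i_\gp$ for every $\gp$.

\begin{lemma}\label{lem:span}
For each $\bi$, the functionals $f\mapsto W_\bi(\diag(t,1)f)$ on $S_{\bk,\bl}(\gn,Q;A)$ span the $\T_Q$-module generated by $W_\bi$. For $A=\CO$ or $\F$, the $W_\bi$ generate the dual of this space over $\T_Q$.
\end{lemma}
\begin{proof}
We may argue one prime at a time. If $v|\gn$, then equivariance under $U(\gn)$ shows that the functional vanishes unless $t_v\equiv1\bmod\gn$, and is independent of such $t_v$. If $v\notin S$, it vanishes unless $t_v$ is integral, and units act trivially or through $\Delta_Q$. Write $W^{(j)}$ for the functional with $t_v=\varpi_v^j$, where $j\ge0$. The usual coset decompositions give
$$W^{(j)}\circ T_v=\Nm(v)W^{(j+1)}+\psi(\varpi_v)W^{(j-1)},\qquad W^{(j)}\circ U_v=\Nm(v)W^{(j+1)}$$
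for $v\notin Q$ and $v\in Q$ respectively. This proves the first assertion. The second follows from the $q$-expansion principle over $\F$ and Nakayama's Lemma.
\end{proof}

\begin{lemma}\label{lem:howe}
\begin{enumerate}
\item Let $v|\gn$, and let $\pi_v$ be an irreducible generic representation of $\GL_2(F_v)$ over $\Qpbar$ whose conductor divides $\gn$. Then the $\phi$-eigenspace of $U(\gn)_v$ in $\pi_v$ is one-dimensional.
\item If $\rhobar$ is geometrically modular of weight $(\bk,\bl)$, then $S_{\bk,\bl}(\gn;\F)[\gm]\ne0$ for some admissible $\gn$.
\end{enumerate}
\end{lemma}
\begin{proof}
This is the construction of Howe vectors. A diagonal matrix conjugates $(U(\gn),\phi)$ to $(J,\phi')$, where $J=\smallmat{1+\gn}{\gn^{-1}}{\gn^3}{1+\gn}$ and $\phi'$ is any given character of conductor $1$. Suppose that $x$ is fixed by $U(\gn)$, and $W(x)\ne0$ for a $\phi'$-Whittaker functional $W$. By the Iwahori decomposition of $J$, the average of $\phi'(-b)\smallmat1b01x$ over $b\in\gn^{-1}/\gn$ is a $\phi'$-eigenvector for $J$. It is non-zero since it has the same image under $W$.

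For (1), take $x$ to be a newvector. Uniqueness holds because an eigenvector is a multiple of the characteristic function of $1+\gn$ in the Kirillov model. For (2), note that an eigenform giving rise to $\rhobar$ has central character $\psi$. It is cuspidal, since the Hecke action on constant terms is Eisenstein. By the $q$-expansion principle some translate $x$ satisfies $W(x)\ne0$, and we take $\gn$ sufficiently divisible.
\end{proof}

Suppose finally that $f$ lies in the summand of \eqref{eqn:automorphic} indexed by $\pi$. Then $c_m(f)$ is the product of $\prod\theta(m)^{k_\theta/2}$ and the value at $\diag(m,1)$ of the finite Whittaker function. The formula for spherical Whittaker functions gives
\begin{equation}\label{eqn:series}
\sum_\bi W_\bi(f)\prod_\gp X_\gp^{i_\gp}=W_{\mathbf{0}}(f)\prod_\gp(1-\gamma_\gp\alpha_\gp X_\gp)^{-1}(1-\gamma_\gp\beta_\gp X_\gp)^{-1}.
\end{equation}
Here $\alpha_\gp,\beta_\gp$ are the Satake parameters of $\pi_\gp$, and
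$$\gamma_\gp=\xi(\varpi_\gp)^{-1}\Nm(\gp)^{-1/2}\prod_{\theta\in\Sigma}\theta(\varpi_\gp)^{k_\theta/2}.$$
Note that $\gamma_\gp^2\alpha_\gp\beta_\gp$ depends only on the weight and the central character, and is a unit times $\prod_{\theta\in\Sigma_\gp}\theta(\varpi_\gp)^{k_\theta-1}$.

\section{Positivity and vanishing}\label{sec:positivity}
\subsection{The minimal cone}
For unramified $p$ the following result is due to D.~Yang~\cite{DY}. The proof we give uses partial Frobenius isogenies.

\begin{proposition}\label{prop:nef}
If $\bk\in\Xi$, then $\CL^\bk$ is nef on $X_U$. Moreover $\CL^\ba$ is ample for some $\ba\in\Xi$.
\end{proposition}
\begin{proof}
For $\theta\in\Sigma_\gp$, put $\br_\theta=\sum_{j=0}^{d_\gp-1}s_\gp^j\be_\theta$. This weight satisfies the inequality of $\Xi$ indexed by $\sigma\theta$ strictly, and the others with equality. The $\br_\theta$ therefore span the cone, and we must show that $\deg_C\CL^{\br_\theta}\ge0$ for any smooth projective connected curve $C$ over $\Fpbar$ mapping to $X_U$. If the image of $C$ lies in no $Z_{\theta'}$, then all the $\CL^{\bh_{\theta'}}$ have non-negative degree and we are done. Otherwise $C$ avoids the cusps, and after passing to a finite cover we may assume that it maps to $\wt{Y}_U$.

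Let $A_0\to A_1\to\cdots$ be the isogenies over $C$ obtained by iterating the one in (D2). Choose a smooth formal lift $\wt{C}$ of $C$ over $W(\Fpbar)$. Let $\CM_j$ be the $(\gp,i)$-component of the value on $\wt{C}$ of the Dieudonn\'e crystal of $A_j$. These are vector bundles, with $p\CM_j\subset\CM_{j+1}\subset\CM_j$. By (D2), the quotient $\CM_j/\CM_{j+1}$ is the line bundle on $C$ of weight $s_\gp^{j+1}\be_\theta$, where $\theta=\theta_{\gp,i,1}$.

The sheaf $\CM_0/\CM_{nd_\gp}$ has a second filtration, by the images of the $p^j\CM_0$. It has $nd_\gp$ graded pieces, each a quotient of the fixed bundle $\CM_0/p\CM_0$. The degrees of such quotients are bounded below by a constant $-c$. The two filtrations have the same total rank, so comparing Euler characteristics gives
$$\frac{p^{nf_\gp}-1}{p^{f_\gp}-1}\deg_C\CL^{s_\gp\br_\theta}\ge-cnd_\gp.$$
Letting $n\to\infty$, we find that $\deg_C\CL^{s_\gp\br_\theta}\ge0$. Since $s_\gp\br_{\theta'}=n_{\theta'}\br_{\sigma^{-1}\theta'}$, composing $C\to\ol{Y}_U$ with powers of $\Phi_\gp$ gives the result for all $\theta'\in\Sigma_\gp$.

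Finally, the Pappas--Rapoport model is closed in a product of flag bundles over the Deligne--Pappas model, and the weight with $k_{\theta_{\gp,i,j}}=j$ is relatively ample (compare \cite{RX}). Parallel weight one is ample on the minimal compactification of the Deligne--Pappas model. Adding a large multiple of it gives the required $\ba$.
\end{proof}

\subsection{Uniform vanishing}
The Taylor--Wiles method requires a single weight to work at infinitely many levels, so Serre vanishing does not suffice. We adapt an argument of Fujita~\cite{Fuj}.

\begin{theorem}\label{thm:vanishing}
There is a constant $c_0$, depending only on $F$ and $p$, such that $H^i(X_U,\CS_{\bw,\bl}\otimes\F)=0$ for all $i>0$, all $U\subset U(N_0)$, all $\bl$, and all $\bw$ of depth greater than $c_0$.
\end{theorem}
\begin{proof}
Let $X=X_{U(N_0)}$. The projection $u:X_U\to X$ is finite, and \'etale away from the cusps. Put $\CK_U=\CS_{\mathbf{2},-\mathbf{1}}\otimes\F$. This is the canonical bundle away from the cusps, and $\CS_{\bw,\bl}\otimes\F\cong\CK_U\otimes\CL^{\bw-\mathbf{2}}$.

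Say that a family of coherent sheaves $\CG_U$ on the $X_U$ is {\em $i$-acyclic} if there is an $m\ge1$ such that $H^i(X_U,\CG_U\otimes\CL^\bk)=0$ for all $U$ and all $\bk\in m\ba+\Xi$. For $i\ge2$, this depends only on the restrictions of the $\CG_U$ to $\ol{Y}_U$. We prove by descending induction on $i$ that $\CK_U$ is $i$-acyclic for $i\ge1$, and that $u^*\CG$ is $i$-acyclic for $i\ge2$ and every coherent $\CG$ on $X$. Both statements are clear for $i>d$, where $d=[F:\Q]$.

Assume them for $i+1$. The Cartier operator is given on $q$-expansions by $\sum c_\nu q^\nu\mapsto\sum c_{p\nu}^{1/p}q^\nu$ (see \cite[\S7.3]{D} for the description of differentials at the cusps). It therefore defines a map $\mathrm{Fr}_*\CK_U\to\CK_U$ which is surjective at the cusps as well as on $\ol{Y}_U$. On $\ol{Y}_U$ its kernel is pulled back from $X$, so the kernel is $(i+1)$-acyclic. Hence there is an $m\ge1$ such that
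$$H^i(X_U,\CK_U\otimes\CL^{p\bk})\longrightarrow H^i(X_U,\CK_U\otimes\CL^\bk)$$
is surjective for all $U$ and all $\bk\in m\ba+\Xi$. This set of weights is stable under multiplication by $p$, and its elements are ample by Proposition~\ref{prop:nef}. Iterating and applying Serre vanishing on each $X_U$ shows that $\CK_U$ is $i$-acyclic.

If $i\ge2$, it follows that $\CL^{\mathbf{2}-j\ba}$ is $i$-acyclic for every $j$. Any $\CG$ is a quotient of a sum of such bundles, and the pull-back of the kernel is $(i+1)$-acyclic. So $u^*\CG$ is $i$-acyclic, which completes the induction. The theorem follows, since $\mathbf{2}+m\ba+\Xi$ contains all weights of sufficiently large depth.
\end{proof}

We increase $c_0$ so that all the coordinates of a deep weight are at least $2$.

\subsection{Freeness}
\begin{proposition}\label{prop:free}
If $\bw$ is deep, then $S_{\bw,\bl}(\gn,Q;\CO)$ is free over $\CO[\Delta_Q]$, and its reduction modulo $\varpi$ is $S_{\bw,\bl}(\gn,Q;\F)$.
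\end{proposition}
\begin{proof}
The subgroup $\CO_{F,(p)}^\times\subset Z$ acts on forms by $\chi_\bw\lambda^2$. We may assume that this agrees with $\psi$, as otherwise both spaces vanish. Put $U=U(\gn^2)\cap U_1(Q)$. Omitting the components at $p$, form the finite abelian group
$$\Gamma=Z\cdot(U(\gn)\cap U_0(Q))\big/\CO_{F,(p)}^\times U.$$
It acts on $Y_U^{\min}$, and on $\CS_{\bw,\bl}$ after twisting by $(\psi\phi)^{-1}$. Our spaces are the invariants of $\ker(\Gamma\to\Delta_Q)$ in $S_{\bw,\bl}(U;A)$. By Theorem~\ref{thm:vanishing}, the sheaf $\CS_{\bw,\bl}$ has no higher cohomology and its sections commute with reduction. So it suffices to show that $S_{\bw,\bl}(U;\CO)$ is projective over $\CO[\Gamma]$, or equivalently cohomologically trivial for the Sylow $p$-subgroup $\Gamma_p$.

The group $\Gamma$ acts freely on $Y_U$. Indeed a fixed point of $g$ gives a prime-to-$p$ self-quasi-isogeny $\gamma$ of an abelian variety, which acts on the Tate module by an element of $gU$ and preserves the polarization up to $\det\gamma\in F^\times$. Then $\gamma^2/\det\gamma$ is an automorphism which preserves the polarization and is trivial on the $N_0$-torsion, so it is the identity. Thus $\gamma$ is a scalar and $g$ is trivial in $\Gamma$.

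An element of $\Gamma$ fixing a cusp is represented by an upper-triangular matrix in $\GL_2(F)$. It permutes the factors of the completion of $\CS_{\bw,\bl}$ described in \S\ref{sec:char0}, multiplying the indices by the ratio of its diagonal entries. If it fixes an orbit of indices, then it is represented by a scalar times a unipotent matrix, so its order is prime to $p$. Hence the completion is coinduced as a module for the stabilizer of the cusp in $\Gamma_p$.

It follows that the Tate cohomology sheaves of $\CS_{\bw,\bl}$ on $Y_U^{\min}/\Gamma_p$ vanish. A \v{C}ech complex for a finite affine cover of the quotient is then a finite resolution of $S_{\bw,\bl}(U;\CO)$ by cohomologically trivial modules.
\end{proof}

\section{Deformation rings}\label{sec:deformation}
\subsection{Local rings}\label{sec:local}
From now on we assume (H). All lifts of $\rhobar$ and of its local restrictions have determinant $\psi\epsilon^{-1}$. Let $R_v$ be the lifting ring of $\rhobar|_{G_{F_v}}$. If $v\nmid p$, it is reduced and flat of pure relative dimension $3$ over $\CO$ \cite{Sho}.

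Let $(\bk,\bl)$ be a weight at $\gp$ with all $k_\theta\ge2$. Choose a character $\eta_\gp:G_{F_\gp}\to1+\varpi\CO$ which corresponds to $\langle\chi_{\bk+2\bl-\mathbf{2}}\rangle^{1/2}$ on inertia. By a {\em type} at $\gp$ we mean one of the following conditions on a lift $r$.
\begin{itemize}
\item The {\em crystalline type} $(\bk,\bl)$: the twist $r\otimes\eta_\gp^{-1}$ is crystalline, with $\theta$-labelled Hodge--Tate weights $\{l_\theta,k_\theta+l_\theta-1\}$.
\item The {\em Barsotti--Tate type} $\tau$: the lift $r$ is potentially crystalline of inertial type $\tau$, with Hodge--Tate weights $\{0,1\}$. In this case we put $(\bk,\bl)=(\mathbf{2},\mathbf{0})$ and $\eta_\gp=1$.
\end{itemize}
By \cite{Kis1}, each type defines a reduced flat quotient of $R_\gp$. It is zero or of pure relative dimension $3+d_\gp$, and its generic fibre is regular. We refer to its irreducible components as the components of the type.

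For a crystalline type, the modules $D_{\mathrm{cris}}(r\otimes\eta_\gp^{-1})$ form a family over the generic fibre \cite{Kis1}. We define
$$a_\gp=\prod_{\theta\in\Sigma_\gp}\theta(\varpi_\gp)^{-l_\theta}\cdot\tr(\varphi^{f_\gp}).$$
By weak admissibility, $a_\gp$ has integral values at all $\Qpbar$-points, so it is integral over the ring. Other choices of $\varpi_\gp$ and $\eta_\gp$ multiply it by an element of $\CO^\times$.

\subsection{Modular components}\label{sec:modular}
We first attach Galois representations to the twisted forms of \S\ref{sec:char0}; compare \cite{DLP}. Let $\pi$ be cuspidal of weight $\bk\ge\mathbf{2}$, possibly ramified over $p$, such that $\pi^{(p)}\otimes(\xi\circ\det)$ has central character $\psi$. This determines the central character $\omega$ of $\pi$.

Let $\wt{F}/F$ be a CM quadratic extension which is split over $p$. Choose a Hecke character $\mu$ of $\wt{F}$ which restricts to $\omega^{-1}$ on $\A_F^\times$ and has infinity type $(z/|z|)^{k_\theta}$. Then $\Pi=\pi_{\wt F}\otimes\mu$ is regular algebraic and conjugate self-dual, and it is cuspidal for all but at most one $\wt F$. It therefore has a Galois representation $r_\Pi$, compatible with $\Pi$ at all finite places (\cite[Thm.~2.1.1]{BLGGT}, \cite{Car}). On $x\in\CO_{\wt F,(p)}^\times$, the character $(\xi\circ\Nm)\mu^{-1}$ of the prime-to-$p$ finite ideles takes the value
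$$\lambda(\Nm x)\,\mu_p(x)\prod_\theta\wt\theta(x)^{k_\theta},$$
where $\wt\theta$ is the chosen extension of $\theta$. This is $p$-adically continuous in $x$, so the character defines a character $\kappa$ of $G_{\wt F}$. It satisfies $\kappa\kappa^c=\psi$, and on inertia over $p$ it is given by the inverse of the displayed expression.

As $\wt F$ varies, the $r_\Pi\otimes\kappa$ patch together \cite{Sor} to a representation $\rho_\pi$ of $G_F$. It has determinant $\psi\epsilon^{-1}$ and corresponds to $\pi^{(p)}\otimes(\xi\circ\det)$ away from $p$. The formula for $\kappa$ on inertia gives:
\begin{itemize}
\item[(LG)] The representation $\rho_\pi|_{G_{F_\gp}}\otimes\eta_\gp^{-1}$ is potentially semistable with Hodge--Tate weights $\{l_\theta,k_\theta+l_\theta-1\}$. Its Weil--Deligne representation is the parameter of $\pi_\gp$, twisted by an unramified character which is independent of $\pi$.
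\end{itemize}

We call a lift of $\rhobar$ {\em modular} if it has the form $\rho_\pi$. Choose $\wt F$ linearly disjoint from the field cut out by $\rhobar$ and $\ol\epsilon$. For any lift $\rho$, the representation $r=\rho|_{G_{\wt F}}\otimes\kappa^{-1}$ is polarized and odd, with $r^c\cong r^\vee\epsilon^{-1}$. By cyclic descent, $\rho$ is modular if and only if $r$ is automorphic. In particular modularity is insensitive to solvable totally real base change preserving (H) \cite[Lemma~2.2.2]{BLGGT}. Conversely, since $p$ is odd, any polarized lift of $\ol{r}$ has a unique twist by a residually trivial character which arises in this way from a lift of $\rhobar$. We use this dictionary to apply results on polarized representations.

\begin{definition}\label{def:modular}
A component of a type at $\gp$ is {\em modular} if it contains the restriction of some $\rho_\pi$ to $G_{F'_{\gp'}}$. Here $F'$ is any totally real field with a prime $\gp'$ and an isomorphism $F'_{\gp'}\cong F_\gp$, and the reduction of $\rho_\pi$ is any representation of $G_{F'}$ which satisfies (H) and restricts to $\rhobar_\gp$. We let $R_\gp^{\bk,\bl}$ be the reduced quotient of $R_\gp$ defined by the union of the modular components of the crystalline type $(\bk,\bl)$.
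\end{definition}

Up to twist, modular components are globally realizable in the sense of \cite[Def.~2.1.9]{CEG}. For the rest of this section, let $S$ be any finite set of primes containing $S_p$ and those where $\rhobar$ ramifies, and fix a type at each $\gp\in S_p$. A {\em tuple} $(C_v)_{v\in S}$ consists of a component of the type for each $v|p$, and a component of $R_v$ for each other $v\in S$. A lift {\em on} the tuple is one which is unramified outside $S$ and lies on every $C_v$. We call the tuple {\em automorphic} if there is a modular lift on it.

\begin{theorem}\label{thm:known}
\begin{enumerate}
\item If all the types are Barsotti--Tate, then every tuple is automorphic.
\item If $C_\gp$ is modular for all $\gp\in S_p$, then there is a lift on $(C_v)$ which is potentially modular. Finitely many of the lifts so obtained become modular over a common totally real Galois extension of $F$, over which {\rm(H)} still holds.
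\end{enumerate}
\end{theorem}
Part (1) follows from \cite[Thm.~4.4.1]{BLGGT} and the potential diagonalizability of potentially Barsotti--Tate representations; see \cite[\S4.4]{GK}. Part (2) is the translation of \cite[Thm.~A]{CEG}, taking $\wt F$ split over $S$ and prescribing the components of unramified lifts at the other primes where $\wt F/F$ or $\kappa$ ramifies. That theorem produces members of weakly irreducible compatible systems, and these are simultaneously potentially automorphic (see \cite[\S2.1]{CEG} and \cite[Thm.~4.5.1]{BLGGT}).

\subsection{Automorphy of tuples}
Our aim is to remove the word ``potentially'' from part (2). Write $\mult(C)$ for the Hilbert--Samuel multiplicity of the special fibre of a component or ring $C$.

To a type at $\gp$ we associate a lattice $L_\gp$ in a representation of $\GL_2(\CO_{F,\gp})$, with central character determined by $\psi$. For a Barsotti--Tate type $\tau$ this is the usual smooth type $\sigma(\tau)$ which detects potentially crystalline representations. For a crystalline type it is the algebraic representation of weight $(\bk,\bl)$, twisted by a character of the determinant as in \S\ref{sec:char0}. The reductions of the $\sigma(\tau)$ span the rational Grothendieck group of mod $p$ representations with this central character (see \cite[\S8.6]{EG}). We may therefore fix an expression $[\ol{L}_\gp]=\sum c_\tau[\ol{\sigma(\tau)}]$, and put
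$$b_\gp=\sum_\tau c_\tau\mult(R_\gp^\tau),$$
where $R_\gp^\tau$ is the ring of the type $\tau$. We use the trivial expression for Barsotti--Tate types. The number $b_\gp$ involves only local data.

\begin{lemma}\label{lem:count}
Suppose that $[F:\Q]$ is even and $S\ne S_p$. Then every lift on an automorphic tuple is modular, and
\begin{equation}\label{eqn:count}
\sum_{(C_v)\ \mathrm{automorphic}}\ \prod_{v\in S}\mult(C_v)=\prod_{\gp\in S_p}b_\gp\prod_{v\in S-S_p}\mult(R_v).
\end{equation}
\end{lemma}
\begin{proof}
This is the argument of \cite{Kis3,GK}. Let $D$ be the totally definite quaternion algebra over $F$ which is split at all finite places. Consider automorphic forms on $D^\times$ with central character $\psi$ and level $(U(\gn),\phi)$ away from $p$, where $\gn$ is a large power of the product of the primes in $S-S_p$. Patching as in \cite[\S6]{EGS} gives an exact functor $M_\infty$ from coefficient systems at $p$ to finitely generated modules over a power series ring over $\widehat\bigotimes_{v\in S}R_v$.

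Let $L=\bigotimes L_\gp$. By (LG), $M_\infty(L)$ is a maximal Cohen--Macaulay module over the quotient defined by the types. Its support is thus a union of components, which are indexed by tuples. Since it is free over the ring of patching variables, each of these tuples is automorphic, and every lift on one of them is modular. Conversely a modular lift gives a point of the support. This is a regular point, since the local components of $\pi$ are generic, so $M_\infty(L)$ is locally free there. Its rank is one by Lemma~\ref{lem:howe}(1) and multiplicity one for types.

The left-hand side of \eqref{eqn:count} is therefore the Hilbert--Samuel multiplicity of $M_\infty(L/\varpi L)$, which is additive in each $[\ol{L}_\gp]$. This reduces us to the case where all the types are Barsotti--Tate, which is Theorem~\ref{thm:known}(1).
\end{proof}

\begin{proposition}\label{prop:tuples}
A tuple is automorphic if and only if its components over $p$ are modular.
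\end{proposition}
\begin{proof}
One implication holds by definition. Suppose then that we are given a tuple whose components over $p$ are modular. We claim that for each $\gp\in S_p$,
\begin{equation}\label{eqn:ineq}
\sum_{C\ \mathrm{modular}}\mult(C)\le b_\gp,
\end{equation}
where $C$ runs over the components of the type at $\gp$. Granting this, let $F'/F$ be a totally real quadratic extension which preserves (H) and in which $S$ splits; we may assume $S\neq S_p$. Over $F'$, every automorphic tuple has modular components over $p$, so \eqref{eqn:count} and \eqref{eqn:ineq} force all such tuples to be automorphic. The lift provided by Theorem~\ref{thm:known}(2) is then modular over $F'$, hence over $F$, as required.

The claim is local, so we are free to change $F$ in proving it. It is trivial for Barsotti--Tate types, so we assume the type at $\gp$ is crystalline.

\smallskip
\noindent{\em Step 1: realizing all the modular components over one field.}
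After a solvable base change which is split over $p$, we may assume that $\rhobar$ is unramified outside $p$. For each modular component $C$ at $\gp$, Theorem~\ref{thm:known}(2) gives a lift $\rho_C$ which is unramified outside $p$ and lies on $C$. All the $\rho_C$ become modular over some Galois extension. By solvable descent they are modular over the decomposition field of a prime above $\gp$, and this prime still has completion $F_\gp$. Making a further quadratic extension split over $p$, we may assume that $[F:\Q]$ is even, $S_p\ne\{\gp\}$, and all the $\rho_C$ are modular. We take $S=S_p\cup\{v_1\}$, where $R_{v_1}$ is formally smooth and parametrizes only unramified lifts \cite[Lemma~4.11]{DDT}.

\smallskip
\noindent{\em Step 2: changing the types at the other primes.}
Let $K=\prod_{\gq\in S_p-\{\gp\}}\GL_2(\CO_{F,\gq})$. Consider automorphic forms on $D^\times$ as in Lemma~\ref{lem:count}, with coefficients $L_\gp$ at $\gp$, completed along the tower of open subgroups of $K$. Let $\mathcal{B}$ be the Banach space obtained by localizing at $\gm$ and inverting $p$. Its $K$-smooth vectors are dense, and are spanned by eigenforms having the given type at $\gp$. Hence $R_\gp$ acts on $\mathcal{B}$ through the ring of that type. The generic fibre of this ring is regular, so $C$ defines an idempotent, and thus a $K$-stable direct summand $\mathcal{B}_C$. It is non-zero because $\rho_C$ is modular.

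Let $H$ be the quotient of a small congruence subgroup of $K$ by its centre, so that $\Lambda=\CO[[H]]$ is a Noetherian local domain of finite global dimension. The group $H$ acts freely on the tower. The dual of $\mathcal{B}_C$ is therefore a non-zero finitely generated projective $\Lambda[1/p]$-module, of some rank $t>0$. It has a finite free resolution, and taking Euler characteristics gives $\dim\Hom_H(V,\mathcal{B}_C)=t\dim V$ for every finite-dimensional smooth $V$.

Take $V$ to be induced from a character of a deeper congruence subgroup which is defined, at each $\gq$, by a matrix of trace zero with irreducible characteristic polynomial over $\CO_F/\gq$. An irreducible representation of $\GL_2(F_\gq)$ containing such a character is supercuspidal \cite[\S14.5]{BH}. We obtain a modular lift $\rho_C'$ which lies on $C$ at $\gp$ and has a supercuspidal Barsotti--Tate type at each $\gq\ne\gp$.

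\smallskip
\noindent{\em Step 3: counting.}
Fix supercuspidal types $\tau_\gq$ with $R_\gq^{\tau_\gq}\ne0$, for instance those of one $\rho_C'$. Let $C$ be any modular component at $\gp$, and let $C_\gq$ be any components of the $R_\gq^{\tau_\gq}$. The $C_\gq$ are modular by Theorem~\ref{thm:known}(1), so by part (2) there is a lift $\rho$ on the resulting tuple.

At $\gq$, neither $\rho$ nor $\rho_C'$ is potentially ordinary, since their Weil--Deligne representations are irreducible. The non-ordinary Barsotti--Tate lifts of the trivial representation lie on a single component (\cite[Cor.~2.5.16]{Kis2}, \cite[Prop.~2.3]{Gee}). After a solvable base change, $\rho$ and $\rho_C'$ therefore lie on common components at all finite places. The minimal automorphy lifting theorem \cite[Thm.~2.3.1]{BLGGT} now shows that $\rho$ is modular; the residual image is adequate by (H). All these tuples are thus automorphic, and \eqref{eqn:count} gives
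$$\sum_{C\ \mathrm{modular}}\mult(C)\prod_\gq\mult(R_\gq^{\tau_\gq})\le b_\gp\prod_\gq\mult(R_\gq^{\tau_\gq}).$$
This proves \eqref{eqn:ineq}.
\end{proof}

\begin{remark}\label{rmk:dieulefait}
Suppose that $\bk+2\bl$ is parallel and $\rhobar|_{G_{F(\zeta_p)}}$ is not dihedral. The proposition then also follows from Theorem~\ref{thm:known}(2) and Dieulefait's theorem that potential modularity implies modularity \cite[Thm.~1.2]{Die}. The idea of comparing multiplicities over two fields is used there, together with a tensor product argument in place of our Steps 2 and 3. We need the general case because $\rhobar$ need not have any weight with $\bk+2\bl$ parallel.
\end{remark}

\section{Forms of deep weight}\label{sec:deep}
\subsection{An integral $R=\T$ theorem}
We return to an admissible level $\gn$ and the set $S$ of primes dividing $p\gn$. Choosing a lift which represents the universal deformation makes $R$ an algebra over $R_p=\widehat\bigotimes_{\gp}R_\gp$. For a deep weight $\bw$, put $B=\widehat\bigotimes_\gp B_\gp^{\bw_\gp,\bl_\gp}$. This is a finite $R_p$-algebra which is reduced and flat over $\CO$.

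\begin{theorem}\label{thm:deep}
If $\bw$ is deep, then there is an isomorphism
$$R\otimes_{R_p}B\stackrel{\sim}{\longrightarrow}\Hom_\CO(S_{\bw,\bl}(\gn;\CO)_\gm,\CO),$$
under which the trace of $\Frob_v$ acts as $T_v$ for $v\notin S$. The functional $W_\bi$ corresponds to $\prod_\gp G_{\gp,i_\gp}(a_\gp)$, where $G_{\gp,i}\in\CO[X]$ has degree $i$ and unit leading coefficient.
\end{theorem}
\begin{proof}
Let $Q$ be a set of Taylor--Wiles primes, possibly empty. Thus for $v\in Q$ we have $\Nm(v)\equiv1\bmod p$, and $\rhobar(\Frob_v)$ has distinct eigenvalues. Choosing one of them as the eigenvalue of $U_v$ defines a maximal ideal $\gm_Q$ of $\T_Q$. Let $M_Q$ be the $\CO$-dual of $S_{\bw,\bl}(\gn,Q;\CO)_{\gm_Q}$, and let $R_Q$ be the deformation ring allowing ramification at $Q$.

We first show that $M_Q$ is a cyclic $R_Q\otimes_{R_p}B$-module. Each $\pi$ which contributes to $M_Q$ defines a point of this ring, by (LG) and Definition~\ref{def:modular}. Hence the ring acts on $M_Q[1/p]$. By local-global compatibility at $Q$, the image of $R_Q$ is that of $\T_Q$. By (LG), the values of $a_\gp$ and of $\gamma_\gp(\alpha_\gp+\beta_\gp)$ differ by a factor independent of $\pi$. The factor is a unit, since both are normalized so that the product of the two eigenvalues has the valuation of $\prod_{\theta\in\Sigma_\gp}\theta(\varpi_\gp)^{w_\theta-1}$. Expanding \eqref{eqn:series} therefore gives
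$$W_\bi=\prod_\gp G_{\gp,i_\gp}(a_\gp)\cdot W_{\mathbf{0}},$$
with polynomials $G_{\gp,i}$ as in the statement. It follows from Lemma~\ref{lem:span} that $M_Q=(R_Q\otimes_{R_p}B)W_{\mathbf{0}}$.

By Proposition~\ref{prop:free}, $M_Q$ is free over $\CO[\Delta_Q]$, so its coinvariants are cyclic and $\CO$-free. The $\pi$ which contribute to the coinvariants are those unramified at $Q$, by the choice of $Q$. The coinvariants are thus the image of $R\otimes_{R_p}B$ in $\prod_\pi\Qpbar$, which is $M_\emptyset$.

We may now patch the $M_Q$ as in \cite[\S3]{Kis2}. For some integer $r$ we obtain rings
$$S_\infty=\CO[[y_1,\ldots,y_{r+4|S|-1}]],\qquad R_\infty=\Bigl(\widehat{\bigotimes_{v\in S}}R_v\Bigr)[[x_1,\ldots,x_{r-d+|S|-1}]],$$
a homomorphism $S_\infty\to R_\infty$, and a surjection $R_\infty/(y_j)\to R$. We also obtain a cyclic module $M_\infty$ over $B_\infty=R_\infty\otimes_{R_p}B$, which is finite free over $S_\infty$ and satisfies $M_\infty/(y_j)\cong M_\emptyset$.

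The ring $B_\infty$ is reduced, and all its components have dimension $r+4|S|=\dim S_\infty$. So the support of $M_\infty$ is a union of components. Since adjoining the $a_\gp$ does not change the generic fibre, the components are indexed by the tuples which are modular over $p$. By Proposition~\ref{prop:tuples}, each carries a modular lift, and this lift contributes to $M_\emptyset$ by Lemma~\ref{lem:howe}(1). The corresponding point is regular, so it lies on only one component. Hence $M_\infty$ is faithful, and $M_\infty\cong B_\infty$. The composite of the surjections
$$B_\infty/(y_j)\longrightarrow R\otimes_{R_p}B\longrightarrow M_\emptyset$$
is therefore an isomorphism, and the theorem follows.
\end{proof}

\section{Forms of arbitrary weight}\label{sec:arbitrary}
\subsection{Amplification}
Let $\bk\in\Xi$, and choose amplifications $(n_\gp,\bw_\gp)$ as in \eqref{eqn:amp}. Put $q_\gp=p^{n_\gp/e_\gp}$ and $V=\prod_\gp V_\gp^{n_\gp}$. Since $d_\gp$ divides $n_\gp$, the operator $V$ multiplies the weight $\bk_\gp$ by $q_\gp$.

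\begin{lemma}\label{lem:amplify}
The map $f\mapsto V(f)\prod_\theta H_\theta^{c_\theta}$ is a Hecke-equivariant injection $S_{\bk,\bl}(U;\F)\to S_{\bw,\bl}(U;\F)$. Its image consists of the forms whose non-zero coefficients have $\gp$-order at least $n_\gp$ for every $\gp$.
\end{lemma}
\begin{proof}
By (D1) and (D3), we need only show that a form $g$ with this property lies in the image. The form $g'=g\prod_\gp\prod_{\theta\in\Sigma_\gp}H_\theta^{q_\gp-c_\theta}$ has the same property, and its weight at $\gp$ is $q_\gp(\bk_\gp+\sum_{\theta\in\Sigma_\gp}\bh_\theta)$. Applying (D4) repeatedly gives $g'=V(f')$ for a cusp form $f'$ of weight $(\bk+\sum\bh_\theta,\bl)$.

Since $c_\theta<q_\gp$, the form $g'$ vanishes on every $Z_\theta$. By (D2) and (D3), the bijection $\prod\Phi_\gp^{n_\gp}$ preserves $Z_\theta$, so $f'$ vanishes there too. By (D1), we have $f'=f\prod H_\theta$ for a cusp form $f$ of weight $(\bk,\bl)$. Its image is a non-zero multiple of $g$.
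\end{proof}

\subsection{The Hecke module}
\begin{theorem}\label{thm:main}
If $\bw$ is deep, then there is an isomorphism
$$\Hom_\F(S_{\bk,\bl}(\gn;\F)_\gm,\F)\cong R\otimes_{R_p}P,\qquad\text{where }\ P=\widehat{\bigotimes_{\gp\in S_p}}P_\gp^{\bw_\gp,\bl_\gp,n_\gp},$$
under which $T_v$ acts as the trace of $\Frob_v$ for $v\notin S$.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:free} and Theorem~\ref{thm:deep}, the dual of $S_{\bw,\bl}(\gn;\F)_\gm$ is $R\otimes_{R_p}B/\varpi B$. By Lemmas~\ref{lem:amplify} and~\ref{lem:span}, the space $S_{\bk,\bl}(\gn;\F)_\gm$ is identified with the annihilator of the $R$-submodule generated by the $W_\bi$ such that $i_\gp<n_\gp$ for some $\gp$.

Fix $\gp$. The polynomials $G_{\gp,i}$ for $i<n_\gp$ form a basis of the polynomials over $\CO$ of degree less than $n_\gp$. The $W_\bi$ with $i_\gp<n_\gp$ therefore generate the image of
$$R\otimes_{R_p}\Bigl(\bigl(\textstyle\sum_{i<n_\gp}R_\gp^{\bw_\gp,\bl_\gp}a_\gp^i\bigr)\,\widehat\otimes\ \widehat{\bigotimes}_{\gq\ne\gp}B_\gq^{\bw_\gq,\bl_\gq}\Bigr).$$
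By right exactness of the tensor product, the quotient by the sum of these images is $R\otimes_{R_p}P$.
\end{proof}

\begin{corollary}\label{cor:artin}
Let $A$ be an Artinian local $\F$-algebra, and let $\rho_A$ be the deformation of $\rhobar$ defined by a local homomorphism $R\to A$. The module of cusp forms $f\in S_{\bk,\bl}(\gn;\F)\otimes_\F A$ such that $T_vf=\tr\rho_A(\Frob_v)f$ for all $v\notin S$ is isomorphic to $\Hom_{R_p}(P,A)$. In particular it depends only on the restrictions of $\rho_A$ to the decomposition groups over $p$.
\end{corollary}
\begin{proof}
By the theorem, the module in question is $\Hom_R(R\otimes_{R_p}P,A)$.
\end{proof}

\subsection{Geometric Serre weights}
\begin{theorem}\label{thm:weights}
For $\bk_\gp\in\Xi_\gp$, the integer
$$m(\rhobar_\gp,\bk_\gp,\bl_\gp)=\max\{0,\ \deg(\rhobar_\gp,\bw_\gp,\bl_\gp)-n_\gp\}$$
is the same for all amplifications with $\bw_\gp$ deep. For $\bk\in\Xi$ and every admissible $\gn$, we have
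\begin{equation}\label{eqn:product}
\dim_\F S_{\bk,\bl}(\gn;\F)[\gm]=\prod_{\gp\in S_p}m(\rhobar_\gp,\bk_\gp,\bl_\gp).
\end{equation}
This is non-zero if and only if $\rhobar$ is geometrically modular of weight $(\bk,\bl)$.
\end{theorem}
\begin{proof}
The algebra $B_\gp^{\bw_\gp,\bl_\gp}\otimes_{R_\gp}\F$ is generated by $a_\gp$. By Nakayama's Lemma its dimension is $\deg(\rhobar_\gp,\bw_\gp,\bl_\gp)$. Its quotient by the span of $1,a_\gp,\ldots,a_\gp^{n_\gp-1}$ is $P_\gp^{\bw_\gp,\bl_\gp,n_\gp}\otimes_{R_\gp}\F$, which thus has dimension $m(\rhobar_\gp,\bk_\gp,\bl_\gp)$. Reducing the isomorphism of Theorem~\ref{thm:main} modulo the maximal ideal of $R$ gives \eqref{eqn:product}, for any choice of deep amplifications. The last assertion follows from Lemma~\ref{lem:howe}(2).

It remains to prove that each factor is independent of the amplification. Multiplying an eigenform by partial Hasse invariants shows that $\rhobar$ is geometrically modular of some deep weight $(\bw',\bl')$. All the factors for this weight, with its trivial amplification, are then positive. Apply \eqref{eqn:product} to the weight equal to $(\bk_\gp,\bl_\gp)$ at $\gp$ and to $(\bw',\bl')$ elsewhere. Neither the left-hand side nor the other factors depend on $(n_\gp,\bw_\gp)$, so the factor at $\gp$ does not either.
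\end{proof}

Let $W(\rhobar_\gp)$ be the set of weights $(\bk+\sum_{\theta\in\Sigma_\gp}j_\theta\bh_\theta,\,\bl)$ at $\gp$ such that $\bk\in\Xi_\gp$, $m(\rhobar_\gp,\bk,\bl)>0$ and all $j_\theta\in\Z_{\ge0}$.

\begin{corollary}\label{cor:local}
The set of weights in which $\rhobar$ is geometrically modular is $\prod_{\gp\in S_p}W(\rhobar_\gp)$. Suppose moreover that $\rhobar':G_{F'}\to\GL_2(\F)$ also satisfies {\rm(H)}, and that there is an isomorphism $F_\gp\cong F'_{\gp'}$ which respects the orderings of the embeddings and identifies $\rhobar_\gp$ with $\rhobar'_{\gp'}$. Then $W(\rhobar_\gp)=W(\rhobar'_{\gp'})$, and the local multiplicities agree.
\end{corollary}
\begin{proof}
By \cite{DK} and (D1), every eigenform is a product of partial Hasse invariants and an eigenform whose weight is in $\Xi$. The first assertion therefore follows from Theorem~\ref{thm:weights}. For the second, compute both multiplicities using an amplification which is deep for both $F$ and $F'$. The rings $R_\gp^{\bw,\bl}$ and $B_\gp^{\bw,\bl}$ are the same in the two cases, by Definition~\ref{def:modular}.
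\end{proof}

\end{document}
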